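# One realization at one frequency determines a white noise potential in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scattering in $\mathbb R^3$ by a compactly supported Gaussian potential that may be as rough as white noise. In that case the operator is the renormalized Anderson Hamiltonian. We prove that the far-field pattern of one realization at one frequency almost surely determines the local strength of the noise and the realization itself. No smallness is assumed. For white noise, Faddeev's scattering transform diverges linearly, and the rate of divergence gives the strength. After subtraction of a deterministic sequence, it converges to the Fourier transform of the realization.

## 1. Introduction

### 1.1 Setting

Let $B_r\subset\mathbb R^3$ be the open ball of radius $r$. Write $D=-i\nabla$, $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$ and $\hat f(\ell)=\int e^{-i\ell\cdot x}f$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $C^\alpha=B^\alpha_{\infty,\infty}$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

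We consider potentials
$$V=a\,h(D)\xi+q, \tag{1.1}$$
where:

- $\xi$ is real white noise on $\mathbb R^3$, and $h$ is real, bounded and radial;
- $0\le a\in C_c^\infty(B_1)$, and $\sigma=a^2$ is the *strength*;
- $q$ belongs to $\mathcal Q$, the set of real distributions compactly supported in $B_1$ that lie in $C^{-s}$ for some $s<1/2$.

The choice $h=\langle\eta\rangle^{-m/2}$ gives the standard microlocally isotropic Gaussian field of order $-m$. Its regularity is just below $(m-3)/2$. White noise is the case $m=0$.

Put $\xi_\varepsilon=\chi(\varepsilon D)h(D)\xi$. The operator is the norm resolvent limit, in probability,
$$H=\lim_{\varepsilon\to0}\big(-\Delta+a\xi_\varepsilon+c_{1,\varepsilon}a^2+c_{2,\varepsilon}a^4+q\big). \tag{1.2}$$
The constants are defined in §2 and depend only on $h$ and $\varepsilon$. When they converge, as for $m>1$, they can be absorbed into $q$.

Fix $k>0$. The data are the values $u^\infty(\hat x,\theta)$, for $\hat x,\theta\in\mathbb S^2$, where
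$$(H-k^2)u=0,\qquad u=e^{ik\theta\cdot x}+u^\infty(\hat x,\theta)\frac{e^{ik|x|}}{|x|}+O(|x|^{-2}).$$
Since $k$ is fixed, this is also the Helmholtz equation in a random medium with coefficient $1-V/k^2$.

### 1.2 Previous results

Li, Liang and Wang [LLW] study the linear problem of a Gaussian *source* at one frequency. They leave the nonlinear problem of a Gaussian *medium* open.

For Gaussian potentials, Lassas, Päivärinta and Saksman [LPS] recovered the strength from one realization in the plane. Caro, Helin and Lassas [CHL] did so in $\mathbb R^3$ for $m=3$. The widest three-dimensional range I know is $14/5<m<4$, in which Wang, Xu and Zhao [WXZ] prove a probabilistic stability estimate. These results use backscattering at high frequencies and recover only $\sigma$.

At one frequency, bounded potentials are determined by the full far-field pattern [SU, Na, No]. Rougher coefficients are usually studied as conductivities, where Hölder exponent $\alpha$ corresponds to a potential of regularity $\alpha-2$. Uniqueness holds for Lipschitz conductivities [HT, CR], and a recent preprint [Hö] reaches $\alpha>\alpha_*\approx0.8146$ in three dimensions. This regularity corresponds to $m\approx0.63$. White noise corresponds to $\alpha$ just below $1/2$.

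The three-dimensional Anderson Hamiltonian was constructed in [La, GUZ]; see also [MO]. I know of no inverse result for it.

### 1.3 Results

For each $\ell\in\mathbb Q^3$ fix orthonormal vectors $e_1,e_2\perp\ell$. For large $\tau\in2^{\mathbb N}$ put
$$\zeta,\ \zeta'=-\tfrac12\ell\pm\Big(\sqrt{\tau^2+k^2-|\ell|^2/4}\;e_2+i\tau e_1\Big).$$
Then $\zeta\cdot\zeta=\zeta'\cdot\zeta'=k^2$ and $\zeta+\zeta'=-\ell$. Faddeev's fundamental solution of $-\Delta-k^2$ is
$$\mathcal G_\zeta(x)=\frac{e^{i\zeta\cdot x}}{(2\pi)^3}\int\frac{e^{i\eta\cdot x}\,d\eta}{|\eta|^2+2\zeta\cdot\eta}.$$
A *Faddeev solution* is a solution of $(H-k^2)u=0$ such that
$$u=e^{i\zeta\cdot x}-\mathcal G_\zeta*(\Delta+k^2)u. \tag{1.3}$$
The distribution $(\Delta+k^2)u$ is supported in $B_1$ and replaces the undefined product $Vu$. When $u$ exists and is unique, set
$$t_\tau(\ell)=\big\langle(\Delta+k^2)u,\ e^{i\zeta'\cdot x}\big\rangle .$$
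Finally, let
$$\Sigma_\tau=\frac1{2\pi^2}\int_0^{2\tau}h(r)^2\,\frac{r^4}{\langle r\rangle^4}\sqrt{1-\frac{r^2}{4\tau^2}}\;dr .$$

**Theorem 1.** *Fix $k,h,a$. There are deterministic numbers $\beta_\tau(\ell)$ and an event of probability one on which the following hold for all $q\in\mathcal Q$ and all $\ell\in\mathbb Q^3$.*

1. *$H$ has no positive eigenvalues, and the scattering problem is uniquely solvable at every positive wavenumber.*
2. *For large dyadic $\tau$, the number $t_\tau(\ell)$ is defined. It is obtained from $u^\infty$ by a procedure that does not involve $h$, $a$ or $q$.*
3. *$t_\tau(\ell)=\Sigma_\tau\hat\sigma(\ell)+O(\tau^{1/2+\kappa})$ for every $\kappa>0$.*
4. *$t_\tau(\ell)-\beta_\tau(\ell)\to\hat V(\ell)$ as $\tau\to\infty$.*

The null set does not depend on $q$, so $q$ may be random and correlated with $\xi$.

**Corollary 2 (reconstruction).** *Let $h=\langle\eta\rangle^{-m/2}$ with $0\le m<1/2$, and let $a\not\equiv0$. One procedure, independent of $(m,a,q)$, almost surely recovers $m$, $\sigma$ and $V$ from $u^\infty$. For white noise,*
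$$\hat\sigma(\ell)=\lim_{\tau\to\infty}\frac{4\pi}{\tau}\,t_\tau(\ell).$$

**Corollary 3 (uniqueness for every $m\ge0$).** *For $j=1,2$ let $V_j=a_j\langle D\rangle^{-m_j/2}\xi_j+q_j$, with $m_j\ge0$, $a_j\not\equiv0$ and deterministic $q_j\in\mathcal Q$. The white noises $\xi_1,\xi_2$ may be coupled arbitrarily. Almost surely, equality of the two far-field patterns at wavenumber $k$ implies*
$$m_1=m_2,\qquad\sigma_1=\sigma_2,\qquad V_1=V_2.$$

These statements concern exact data, and no stability estimate is claimed. They hold almost surely and do not imply deterministic uniqueness at this regularity.

### 1.4 Method

Faddeev's Green operator gains a factor $\tau^{-1}$. White noise generates an effective potential $\tau\sigma/4\pi$, so it is not a small perturbation. We isolate this effective potential by eliminating the frequencies far from the characteristic circle, and we invert it using integrating factors. The two Faddeev solutions then have reciprocal amplitudes $e^{\phi}$ and $e^{-\phi}$. Their product is the derivative of $t_\tau$ with respect to the potential. Gaussian concentration therefore shows that $t_\tau-\hat V$ is asymptotically deterministic.

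We use the exponential transform of [HL], the frequency splitting of [PPU] and the spaces of [HT]. The integrating factors are in the spirit of [NU, ER]. The use of the noncommutative Khintchine inequality for random Schrödinger operators follows [BDH]. The concentration step adapts the Maurey–Pisier rotation argument [Pi].

## 2. The operator

We give the construction because we need its precise form. Write $\mathcal C^{\alpha-}$ for the distributions that lie in $C^{\alpha-\kappa}$, with a polynomial weight at infinity, for every $\kappa>0$. An exponent $\beta+$ means $\beta+\kappa$ for every $\kappa>0$.

We use Bony's decomposition $fg=f\prec g+f\circ g+f\succ g$. The following maps are continuous and bounded on bounded sets ([Bo, GIP]; see [GH] for weights).

- The paraproduct $\prec\,:C^\alpha\times C^\beta\to C^{\beta+\min(\alpha,0)}$, if $\alpha\ne0$.
- The resonant product $\circ:C^\alpha\times C^\beta\to C^{\alpha+\beta}$, if $\alpha+\beta>0$.
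- The commutator $(f\prec g)\circ g'-f(g\circ g')$ from $C^\alpha\times C^\beta\times C^\gamma$ to $C^{\alpha+\beta+\gamma}$, if $0<\alpha<1$ and $\beta+\gamma<0<\alpha+\beta+\gamma$.
- The remainder $X\mapsto\Psi(x,X)-\partial_X\Psi(x,X)\prec X$ from $C^\alpha$ to $C^{2\alpha}$, if $0<\alpha<1/2$ and $\Psi$ is smooth and compactly supported in $x$.

With $U_j=\nabla X_j$, define the stationary fields
$$X_1=-\langle D\rangle^{-2}\xi_\varepsilon,\qquad X_2=\langle D\rangle^{-2}(|U_1|^2-c_{1,\varepsilon}),$$
$$X_3=2\langle D\rangle^{-2}(U_1\cdot U_2),\qquad X_4=|U_2|^2+2U_1\circ U_3-c_{2,\varepsilon}.$$
The constants are chosen so that $X_2$ and $X_4$ have mean zero.

**Lemma 4.** *As $\varepsilon\to0$, the tuple $\Xi_\varepsilon=(X_1,X_2,X_3,X_4)$ converges in probability in $\mathcal C^{1/2-}\times\mathcal C^{1-}\times\mathcal C^{3/2-}\times\mathcal C^{0-}$ to a limit $\Xi$.*

*Proof.* A centered stationary field in a fixed Wiener chaos with spectral density $O(\langle\eta\rangle^{-3-2\alpha+})$ lies in $\mathcal C^{\alpha-}$, by hypercontractivity and Besov embedding. We bound each chaos component by a majorant independent of $\varepsilon$. Convergence then follows by dominated convergence. The density of a Wick product is at most a constant times the convolution of the densities of its factors.

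The densities of $U_1$ and $U_2$ are $O(\langle\eta\rangle^{-2})$ and $O(\langle\eta\rangle^{-3})$. Hence the Wick part of $U_1\cdot U_2$ has density $O(\langle\eta\rangle^{-2+})$. The remaining part is a constant times $J(D)\cdot U_1$, where
$$J(\eta)=\int\frac{\chi(\varepsilon\theta)^2h(\theta)^2}{\langle\theta\rangle^4}\,\frac{\theta\cdot(\theta+\eta)}{\langle\theta+\eta\rangle^2}\,\theta\,d\theta .$$
The region $|\theta|\le2|\eta|$ contributes $O(1)$. On its complement, subtract the integrand at $\eta=0$, which is odd. The difference is $O(|\eta|\langle\theta\rangle^{-4})$. So $J$ is uniformly bounded and converges pointwise, and $U_3$ has density $O(\langle\eta\rangle^{-4+})$.

The Wick parts of $|U_2|^2$ and $U_1\circ U_3$ have density $O(\langle\eta\rangle^{-3+})$. For the second of these, note that the two input frequencies are comparable and $\gtrsim|\eta|$.

Contracting the outer $U_1$ in $U_1\circ U_3$ with the factor $U_1$ of $U_1\cdot U_2$ gives a bounded multiplier applied to $U_2$. Indeed, the argument for $J$ is unchanged by the resonant cutoff.

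The other nonconstant contractions lie in the second chaos. Their kernels are bounded by $\langle\theta_1\rangle^{-1}\langle\theta_2\rangle^{-1}$ times $I(\theta_1,-\theta_2)$ or $I(\theta_2,\theta_1+\theta_2)$, where
$$I(\eta,\eta')=\int\frac{d\theta}{\langle\theta\rangle^2\langle\theta+\eta\rangle\langle\theta+\eta'\rangle}\lesssim(1+|\eta|+|\eta'|)^{-1+}.$$
This bound follows from $\langle\eta\rangle^{1-\kappa}\lesssim\langle\theta\rangle^{1-\kappa}+\langle\theta+\eta\rangle^{1-\kappa}$, Hölder's inequality and symmetry. The kernels are thus $O(\langle\theta_1\rangle^{-3/2+}\langle\theta_2\rangle^{-3/2+})$, and the densities are $O(\langle\eta\rangle^{-3+})$. ∎

Put
$$W=aX_1+a^2X_2+a^3X_3,$$
$$Y=e^{2W}\big(a\xi_\varepsilon+c_{1,\varepsilon}a^2+c_{2,\varepsilon}a^4+q-\Delta W-|\nabla W|^2\big).$$
Both are compactly supported in $B_1$.

**Lemma 5.** *For $s<1/2$, the distribution $Y\in\mathcal C^{-1/2-}$ is given by an expression that is continuous in $\Xi_\varepsilon$ and $q\in C^{-s}$, and bounded on bounded sets.*

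*Proof.* Let $T=X_2\nabla a^2+X_3\nabla a^3\in\mathcal C^{1-}$. Expanding and using the equations for the $X_j$ gives
$$e^{-2W}Y=q-a^4\big(|U_2|^2+2U_1\cdot U_3-c_{2,\varepsilon}\big)-2(\nabla a+aX_1\nabla a+aT)\cdot U_1+Z,$$
where $Z\in\mathcal C^{0-}$ is a sum of classically defined products.

Multiplication by $T$, or by $e^{2(W-aX_1)}\in\mathcal C^{1-}$, is continuous on $\mathcal C^{-1/2-}$. It remains to multiply by $e^{2aX_1}$. This is classical for $q$ and $Z$.

For $f=\partial_X\Psi(x,X_1)$ we have
$$fU_1=\nabla[\Psi(x,X_1)]-(\nabla_x\Psi)(x,X_1)=f\prec U_1+f^\sharp,\qquad f^\sharp\in\mathcal C^{0-}.$$
This handles the third term. For the second, take $f=a^4e^{2aX_1}$ and write
$$f\big(|U_2|^2+2U_1\cdot U_3-c_{2,\varepsilon}\big)=fX_4+2(fU_1)\prec U_3+2(fU_1)\succ U_3$$
$$\qquad+2f^\sharp\circ U_3+2\big[(f\prec U_1)\circ U_3-f(U_1\circ U_3)\big].$$
Each term is continuous by the facts listed above. ∎

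For $\tau\ge1$ let $H^{\pm1}_\tau$ have norm $\|(\tau+|D|)^{\pm1}f\|_2$. Let $\|\cdot\|_\tau$ be the operator norm from $H^1_\tau$ to $H^{-1}_\tau$. Multiplication operators satisfy
$$\|g_0+\nabla\cdot g_1\|_\tau\lesssim\tau^{-2}\|g_0\|_\infty+\tau^{-1}\|g_1\|_\infty,\qquad\|g\|_\tau\lesssim\tau^{s-2}\|g\|_{C^{-s}}\quad(0<s<1). \tag{2.1}$$
The second bound follows from the first by splitting $g$ at frequency $\tau$.

For $u=e^Wv$, the quadratic form of the regularized operator is
$$\int e^{2W}|\nabla v|^2+\langle Y,|v|^2\rangle,\qquad v\in H^1. \tag{2.2}$$
By (2.1) it is closed and bounded below. By Lemmas 4 and 5 these forms converge in norm on $H^1$, and $e^W$ converges uniformly. This proves the convergence in (1.2).

From now on $X_j,W,Y$ denote the limits. A *solution* of $(H-k^2)u=0$ is a function $u=e^Wv$ with $v\in H^1_{\rm loc}$ and
$$-\nabla\cdot e^{2W}\nabla v+(Y-k^2e^{2W})v=0.$$

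## 3. Deterministic estimates

Fix $\ell$ and write $x_1=x\cdot e_1$. Let
$$p(\eta)=|\eta|^2+2\zeta\cdot\eta,\qquad P=p(D),\qquad G=p(D)^{-1}.$$
The zero set of $p$ is a circle through $0$ of radius $\sqrt{\tau^2+k^2}$. Let $d(\eta)$ be the distance to it, and put
$$w=(1+d)(\tau+d),\qquad[\eta]=1+|\eta|/\tau .$$
Then $|p|\asymp d(\tau+d)$, $\tau+d\asymp\tau[\eta]$, and $|\{d\le\lambda\}|\lesssim\lambda^2(\tau+\lambda)$. Summing over dyadic shells gives
$$\int_{d\le\lambda}|p|^{-1}\lesssim\lambda,\qquad\int[\eta]^{-2}|p|^{-1}\lesssim\tau,\qquad\int w^{-2}\lesssim\frac{\log\tau}{\tau}. \tag{3.1}$$

Let $\mathcal H_\pm$ have norm $\|f\|_\pm=\|w(D)^{\pm1/2}f\|_2$. Let $\|\cdot\|_*$ be the operator norm from $\mathcal H_+$ to $\mathcal H_-$. Since $w(\eta+\theta)\lesssim\langle\theta\rangle^2w(\eta)$, multiplication by a test function is bounded on both spaces.

By the definitions and the Hausdorff–Young inequality,
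$$\|f\|_2\le\tau^{-1/2}\|f\|_+,\qquad\|f\|_{H^1_\tau}\lesssim\tau^{1/2}\|f\|_+,\qquad\|f\|_4\lesssim\Big(\frac{\log\tau}\tau\Big)^{1/4}\|f\|_+. \tag{3.2}$$
Let $\Pi,\Pi'$ be bounded Fourier multipliers supported in $\{1+d\gtrsim\lambda\}$ and $\{1+d\gtrsim\lambda'\}$, with $1\le\lambda,\lambda'\le\tau$. Comparing weights gives
$$\|\Pi T\Pi'\|_*\lesssim\tau(\lambda\lambda')^{-1/2}\|T\|_\tau. \tag{3.3}$$

Write $\|\cdot\|_{r,2}$ for the norm of $L^r_{x_1}L^2_{x'}$. The next estimates are those of [SU] and [HT], at energy $k^2$.

**Lemma 6.** *For compactly supported $g$ and a test function $\varphi$,*
$$\|Gg\|_{\infty,2}\le\tau^{-1}\|g\|_{1,2},\qquad\|\varphi G\varphi g\|_+\lesssim_\varphi\|g\|_-.$$

*Proof.* After translating $\eta$ by $\operatorname{Re}\zeta$,
$$p=(\eta_1+i\tau+i\omega)(\eta_1+i\tau-i\omega),\qquad\omega^2=|\eta'|^2-k^2,\quad\operatorname{Re}\omega\ge0.$$
In the variable $x_1$, the inverse of the first factor has a kernel of $L^1$ norm at most $1/\tau$. The inverse of the second has a kernel bounded by $1$. This gives the first estimate.

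The function $1/d$ is uniformly locally integrable, so $|\hat\varphi|*|p|^{-1}\lesssim w^{-1}$. Hence $\||p|^{-1/2}\widehat{\varphi g}\|_2\lesssim\|g\|_-$, and the second estimate follows by duality. ∎

Let $\mathcal H_-^0$ consist of the elements of $\mathcal H_-$ supported in $\overline{B_2}$. Put $\mathcal F=G\mathcal H_-^0$, with norm $\|\psi\|_{\mathcal F}=\|P\psi\|_-$. Then $\|\varphi\psi\|_+\lesssim\|\psi\|_{\mathcal F}$ for test functions $\varphi$. Every $\psi\in H^1$ supported in $\overline{B_2}$ belongs to $\mathcal F$, with $\|\psi\|_{\mathcal F}\lesssim\|\psi\|_+$.

The next lemma inverts a smooth potential of the critical size $\tau$.

**Lemma 7.** *Let $s$ range over a bounded subset of $C_c^\infty(B_1)$. For large $\tau$, the map $P+\tau s:\mathcal F\to\mathcal H_-^0$ has a uniformly bounded inverse.*

*Proof.* It is a compact perturbation of an isomorphism, so an a priori bound suffices.

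Let $(P+\tau s)\psi=f_0$ and put $y=\psi-Gf_0$. Then $(P+\tau s)y=f$, where $f=-\tau sGf_0$ is supported in $B_1$ and $\|f\|_2\lesssim\tau^{1/2}\|f_0\|_-$. We claim that
$$\|y\|_{L^2(B_1)}\lesssim\tau^{-1}\|f\|_2. \tag{3.4}$$
This implies $\|Py\|_-\le\tau^{-1/2}\|Py\|_2\lesssim\|f_0\|_-$, which proves the lemma.

Let $N=\tau^{-1}\|f\|_2+\|y\|_{L^2(B_1)}$. Then $\|Py\|_2\lesssim\tau N$ and $\|y\|_{\infty,2}\lesssim N$.

Choose $\varphi\in C_c^\infty(B_1)$ with $\|\varphi\|_2=(2\pi)^{-3/2}$. For $M\ge1$ define wave packets
$$y_\theta=\big(M^{3/2}\varphi(M\cdot)\big)*(e^{-i\theta\cdot x}y),\qquad\theta\in\mathbb R^3.$$
With $P_\theta=p(D+\theta)=p(\theta)+2(\theta+\zeta)\cdot D-\Delta$, they satisfy
$$(P_\theta+\tau s)y_\theta=f_\theta+\tau r_\theta,\qquad r_\theta=sy_\theta-(sy)_\theta.$$
The right side is supported in $B_2$. Plancherel's theorem in $\theta$ gives
$$\int\|r_\theta\|_2^2\,d\theta\lesssim M^{-2}N^2,\qquad\int\|y_\theta\|_{H^2(B_{2L})}^2\,d\theta\lesssim_LM^4N^2,$$
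$$\|y\|_{L^2(B_1)}^2\le\int\|y_\theta\|_{L^2(B_2)}^2\,d\theta.$$

If $d(\theta)>\tau/4$, then $|p(\theta)|\gtrsim(\tau+|\theta|)^2$. Therefore
$$\|y_\theta\|_{L^2(B_2)}\lesssim\tau^{-2}\|(Py)_\theta\|_2+\tau^{-1}\|y_\theta\|_{H^2(B_2)}.$$

If $d(\theta)\le\tau/4$, the real and imaginary parts of $\nu=(\theta+\zeta)/\tau$ are bounded and uniformly independent. The Cauchy transform in the planes they span solves $2\nu\cdot Dg=s$, with $|\partial^\alpha g|\lesssim\langle x\rangle^{-1}$ uniformly in $\theta$. For $g_L=\chi(x/L)g$ we have $2\nu\cdot Dg_L=s+O(L^{-2})1_{B_{2L}}$. Hence
$$P_\theta(e^{g_L}y_\theta)=e^{g_L}\Big[f_\theta+\tau r_\theta+1_{B_{2L}}\,O\big(\tau L^{-2}|y_\theta|+|y_\theta|+|\nabla y_\theta|\big)\Big].$$
The function $e^{g_L}y_\theta$ differs from $y_\theta$ by a compactly supported function. So it equals $p(D+\theta)^{-1}$ applied to the right side. Lemma 6 gives
$$\|y_\theta\|_{\infty,2}\lesssim\tau^{-1}\|f_\theta\|_2+\|r_\theta\|_2+L^{-1}\|y_\theta\|_{\infty,2}+C_L\tau^{-1}\|y_\theta\|_{H^1(B_{2L})}.$$
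Fix $L$ large enough to absorb the third term.

Squaring and integrating over both ranges of $\theta$ yields
$$\|y\|_{L^2(B_1)}\lesssim\tau^{-1}\|f\|_2+(M^{-1}+M^2\tau^{-1})N.$$
Taking $M$ large and then $\tau$ large proves (3.4). ∎

Note that $0\le\Sigma_\tau\lesssim\tau$. Let $\phi$ be the solution of
$$2\tau(e_2+ie_1)\cdot D\phi=-\Sigma_\tau\sigma$$
given by the Cauchy transform. It is bounded in every $C^n$, uniformly in $\tau$. Define the amplitude
$$A=1-\Sigma_\tau G(\sigma e^\phi)\in1+\mathcal F.$$

**Lemma 8.** *For every $n$, $\|A-e^\phi\|_{C^n}\lesssim\tau^{-1/2}$. Moreover,*
$$\|(P+\Sigma_\tau\sigma)A\|_-\lesssim1,\qquad-\langle PA,e^{-i\ell\cdot x}\rangle=\Sigma_\tau\hat\sigma(\ell).$$

*Proof.* Let $l(\eta)=2(e_2+ie_1)\cdot\eta$. By Liouville's theorem, $e^\phi=1-\tau^{-1}\Sigma_\tau\,l(D)^{-1}(\sigma e^\phi)$. Since $|p/\tau-l|\lesssim\langle\eta\rangle^2/\tau$,
$$|\tau/p-1/l|\lesssim\tau^{-1/2}\langle\eta\rangle\big(d^{-3/2}+|l|^{-3/2}\big).$$
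The last factor is uniformly locally integrable, and $\widehat{\sigma e^\phi}$ decays rapidly. This proves the first claim. The second follows from $(P+\Sigma_\tau\sigma)A=\Sigma_\tau\sigma(A-e^\phi)$.

On each plane parallel to $e_1,e_2$, the factor $e^{-i\ell\cdot x}$ is constant. The function
$$\Sigma_\tau\sigma(e^\phi-1)=-\tau\,l(D)(e^\phi-1-\phi)$$
has integral zero on that plane, because $e^\phi-1-\phi=O(|x|^{-2})$. This gives the third claim. ∎

## 4. Random estimates

Write $Z_\tau\lessapprox z_\tau$ if, outside a null set independent of $q$, for every $\kappa>0$ one has $Z_\tau\le\tau^\kappa z_\tau$ for all large dyadic $\tau$. If $Z_\tau$ does not involve $q$, this follows by Borel–Cantelli from $\mathbb EZ_\tau\lesssim_\kappa\tau^\kappa z_\tau$.

### 4.1 Expansion at scale $\tau$

Let $X_j^<=\chi(D/\tau)X_j$ and $X_j^>=X_j-X_j^<$. Put $W^<=\sum_{j\le3}a^jX_j^<$ and $W^>=W-W^<$. Define
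$$L[b]=-(\nabla+i\zeta)\cdot b\,(\nabla+i\zeta)-k^2b.$$
Substituting into (2.2) shows that $u=e^{i\zeta\cdot x+W^>}v$ solves $(H-k^2)u=0$ exactly when $(P+K)v=0$, where $b=e^{2W^>}-1$ and
$$K=L[b]+\Delta W^<+\nabla\cdot(b\nabla W^<)+(1+b)|\nabla W^<|^2+e^{-2W^<}Y.$$
All terms after the first act by multiplication. The coefficients are supported in $B_1$.

Define the stationary operators
$$K_1=L[2X_1^>]+\Delta X_1^<,$$
$$K_2=L\big[2X_2^>+2(X_1^>)^2\big]+2\nabla\cdot(X_1^>\nabla X_1^<)+(\Delta-1)X_2^<+|\nabla X_1^<|^2.$$
In products such as $K_1a$, the function $a$ acts by multiplication.

**Lemma 9.** *We have $\|K_1a\|_\tau\lessapprox\tau^{-1/2}$, $\|aK_2a\|_\tau\lessapprox\tau^{-1}$, and*
$$\|aK_1-K_1a\|_\tau+\|K-K_1a-aK_2a\|_\tau\lessapprox\tau^{-3/2}.$$

*Proof.* Lemma 4 gives, uniformly on $B_1$ and for $j\le3$,
$$|X_j^>|\lessapprox\tau^{-j/2},\qquad|\Delta X_j^<|\lessapprox\tau^{2-j/2},\qquad|\nabla X_1^<|\lessapprox\tau^{1/2},$$
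$$|X_j^<|+|\nabla X_2^<|+|\nabla X_3^<|\lessapprox1.$$
With $O$ understood in the sense of $\lessapprox$, it follows that
$$\begin{aligned}
b&=2aX_1^>+2a^2\big(X_2^>+(X_1^>)^2\big)+O(\tau^{-3/2}),\\
\Delta W^<&=a\Delta X_1^<+a^2(\Delta-1)X_2^<+O(\tau^{1/2}),\\
b\nabla W^<&=2a^2X_1^>\nabla X_1^<+O(\tau^{-1/2}),\\
(1+b)|\nabla W^<|^2&=a^2|\nabla X_1^<|^2+O(\tau^{1/2}).
\end{aligned}$$
Also $\|e^{-2W^<}\|_{C^{1/2+2\kappa}}=O(\tau^{3\kappa})$, so $\|e^{-2W^<}Y\|_{C^{-1/2-\kappa}}=O(\tau^{3\kappa})$.

Now apply (2.1) and $\|L[b]\|_\tau\lesssim\|b\|_\infty$. Commuting $a$ with a derivative gains a factor $\tau^{-1}$ in $\|\cdot\|_\tau$. ∎

Fix $0<\delta\le1/10$ and put $\mu=\tau^\delta$. Define the Fourier multipliers
$$\mathsf n=\chi\big(|p|/(\tau\mu)\big),\qquad\mathsf f=1-\mathsf n,\qquad F=\mathsf f/p.$$
Thus $\mathsf n$ is supported in $\{d\lesssim\mu\}$ and $\mathsf f$ in $\{d\gtrsim\mu\}$. The operator $F$ is $\mathsf f$ times a multiplier that is bounded from $\mathcal H_-$ to $\mathcal H_+$.

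Let $y(\theta)=1-\chi(\theta/\tau)$. Up to the factor $(2\pi)^{-3}$, the Fourier kernel of $K_1$ from $\eta'$ to $\eta=\eta'+\theta$ is
$$\hat X_1(\theta)\big[y(\theta)(p(\eta)+p(\eta'))-|\theta|^2\big]=:\hat\xi(\theta)\,\mathfrak b(\eta,\eta'). \tag{4.1}$$
This uses the identity $2(\eta+\zeta)\cdot(\eta'+\zeta)-2k^2=p(\eta)+p(\eta')-|\theta|^2$. The definition of $K_1$ also gives
$$|\mathfrak b(\eta,\eta')|\lesssim\frac{[\eta][\eta']}{[\eta-\eta']^2}\lesssim\frac{[\eta']^3}{[\eta]}. \tag{4.2}$$
The moment formulas below hold for the regularized noise and pass to the limit by dominated convergence.

### 4.2 First order

**Lemma 10.** *We have*
$$\|K_1a\|_*\lessapprox1,\qquad\|\mathsf fK_1a\,\mathsf f\|_*\lessapprox\mu^{-1/2},\qquad\|\mathsf nK_1a\,\mathsf n\|_*\lessapprox(\mu/\tau)^{1/2}.$$
*The function $z=FK_1aA$ satisfies $\|z\|_{L^4(B_3)}\lessapprox\tau^{-1/2}$ and $\|\nabla z\|_{L^2(B_3)}\lessapprox\tau^{1/2}$.*

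*Proof.* We use two inequalities for Schatten norms with $2\le r<\infty$. The first is $\|a\,g(D)\|_{S_r}\le\|a\|_r\|g\|_r$ [Si, Theorem 4.1]. The second is the noncommutative Khintchine inequality [LP]: for independent standard Gaussians $\gamma_j$,
$$\mathbb E\Big\|\sum\gamma_jT_j\Big\|_{S_r}\lesssim_r\Big\|\Big(\sum T_j^*T_j\Big)^{1/2}\Big\|_{S_r}+\Big\|\Big(\sum T_jT_j^*\Big)^{1/2}\Big\|_{S_r}.$$

Let $Z=n(D)\xi$ with $n$ bounded. Expanding $\xi$ in an orthonormal basis gives $g(D)\,aZ\,g(D)=\sum\gamma_jT_j$. By Parseval's identity, applied at each output frequency,
$$\sum\|T_j\psi\|_2^2\lesssim\|g\|_2^2\,\|a\,g(D)\psi\|_2^2 .$$
The analogous bound holds for the adjoints. Hence
$$\mathbb E\|g(D)\,aZ\,g(D)\|_{L^2\to L^2}\lesssim_r\|g\|_2\|g\|_r.$$
For $g=w^{-1/2}1_{\lambda\le1+d\le\Lambda}$ with $\Lambda\lesssim\tau$, (3.1) bounds the right side by
$$C\tau^{3/r}\big(\Lambda/(\tau\lambda)\big)^{1/2}. \tag{4.3}$$

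We may replace $K_1a$ by $L[2aX_1^>]+a\Delta X_1^<$, at a cost $\lessapprox\tau^{-1/2}$ in $\|\cdot\|_*$. Restrict both frequencies to $d\le\tau$. The operator is then a finite sum of terms $aZ$, composed with bounded multipliers, where $Z=\tau^2X_1^>$ or $Z=\Delta X_1^<$. Apply (4.3) with $r$ large and $(\lambda,\Lambda)\asymp(1,\tau)$, $(\mu,\tau)$ and $(1,\mu)$, respectively. If either frequency has $d>\tau$, use (3.3) and Lemma 9 instead. This proves the operator bounds.

The function $aA$ is bounded in the Schwartz space. By (4.2), (3.1) and Minkowski's inequality,
$$\mathbb E|z(x)|^2+\tau^{-2}\,\mathbb E|\nabla z(x)|^2\lesssim\int w^{-2}\lesssim\tau^{-1}\log\tau.$$
Since $z$ is Gaussian, the remaining bounds follow. ∎

### 4.3 Second order

**Lemma 11.** *Let $\Phi=F$ or $\Phi=(1+\mathsf n)F$, and put*
$$R_\Phi=a(K_2-K_1\Phi K_1)a-\Sigma_\tau\sigma.$$
*Then $\|R_\Phi\|_*\lessapprox\mu^{-1/2}$ and $\|R_\Phi A\|_-\lessapprox1$.*

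*Proof.* By (3.3) and Lemmas 9 and 10, each of the three terms of $R_\Phi$ has norm $\lessapprox\mu^{-1/2}$ after composition with $\mathsf f$ on either side. It remains to estimate $\mathsf nR_\Phi\mathsf n$ and $R_\Phi A$.

The mean of $K_2-K_1\Phi K_1$ is a Fourier multiplier $\Sigma(D)$. Write
$$R_\Phi=R^\circ+a(\Sigma(D)-\Sigma_\tau)a.$$

*Step 1: the centered part.* The centered part of $K_2-K_1\Phi K_1$ maps $e^{i\eta'\cdot x}$ to $e^{i\eta'\cdot x}$ times a stationary field in the second chaos. We claim that the spectral density of this field at $\eta-\eta'$ is
$$\lesssim\tau^{-1}\log\tau\;[\eta']^6[\eta]^{-2}. \tag{4.4}$$

For $K_1\Phi K_1$, use (4.2) and $|\Phi|\lesssim1/w$. The density is at most a constant times
$$\int|\mathfrak b(\eta,\omega)\Phi(\omega)\mathfrak b(\omega,\eta')|^2d\omega\lesssim[\eta]^2[\eta']^6\int[\eta-\omega]^{-4}w(\omega)^{-2}d\omega.$$
The last integral is $\lesssim\tau^{-1}\log\tau\,[\eta]^{-4}$. To see this, use (3.1) on $|\omega|\le10\tau$ and $w\asymp\tau^2[\omega]^2$ elsewhere.

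For $K_2$, it suffices to show that the centered parts of
$$X_2^>,\qquad(X_1^>)^2,\qquad\tau^{-1}X_1^>\nabla X_1^<,\qquad\tau^{-2}\big((\Delta-1)X_2^<+|\nabla X_1^<|^2\big)$$
have densities $O(\tau^{-5}[\theta]^{-4})$. For the first, this was shown in Lemma 4. For the next two, convolve the densities of the factors. The kernel of the fourth is bounded by
$$C\tau^{-2}\langle\theta_1\rangle^{-1}\langle\theta_2\rangle^{-1}\big|\chi(\theta_1/\tau)\chi(\theta_2/\tau)-\chi((\theta_1+\theta_2)/\tau)\big|.$$
It vanishes unless $|\theta_1+\theta_2|\le4\tau$ and $\max|\theta_i|\ge\tau/2$, which gives the required density bound. This proves (4.4).

For smooth $f$, Minkowski's inequality in $\eta'$ now gives
$$\mathbb E|\widehat{R^\circ f}(\eta)|^2\lesssim\tau^{-1}\log\tau\;[\eta]^{-2}\,\big\|[\cdot]^3\widehat{af}\big\|_1^2.$$
Taking $f=A$ and using (3.1) gives $\mathbb E\|R^\circ A\|_-^2\lesssim\log\tau$. Taking $f=e^{i\eta'\cdot x}$ bounds the Hilbert–Schmidt norm of the near block:
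$$\mathbb E\|\mathsf nR^\circ\mathsf n\|_*^2\lesssim\frac{\log\tau}\tau\Big(\int_{d\lesssim\mu}w^{-1}\Big)^2\lesssim\frac{\mu^2\log\tau}{\tau}.$$

*Step 2: the mean.* By (4.2) and (3.1), $|\Sigma(\eta)|\lesssim\tau[\eta]^6$ for all $\eta$. We claim that, for any fixed $C_0$,
$$\Sigma(\eta)=\Sigma_\tau+O(\mu\log\tau)\qquad\text{if }d(\eta)\le C_0\mu. \tag{4.5}$$
Assume this for the moment. Since $\hat a$ and $\widehat{aA}$ decay rapidly and $d(0)=0$, we obtain
$$\|a(\Sigma(D)-\Sigma_\tau)a\,\mathsf n\|_{L^2\to L^2}+\|a(\Sigma(D)-\Sigma_\tau)aA\|_2\lesssim\mu\log\tau.$$
Together with (3.2) and Step 1, this proves the lemma.

To prove (4.5), let $S(\theta)=(2\pi)^{-3}h(\theta)^2\langle\theta\rangle^{-4}$, $p_0=p(\eta)$ and $p_1=p(\eta+\theta)$. By (4.1) and the definition of $K_2$,
$$\Sigma(\eta)=\int S\,\Big\{2y^2p_0+(1-y)^2|\theta|^2-\Phi(\eta+\theta)\big(|\theta|^2-yp_0-yp_1\big)^2\Big\}\,d\theta.$$
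By (3.1), replacing $\Phi(\eta+\theta)$ by $1/p_1$ costs $O(\mu)$.

From here on, integrals are limits over centered balls, so odd terms vanish. Since $p_1=p_0+|\theta|^2+2(\eta+\zeta)\cdot\theta$, the braces reduce, up to an odd term, to
$$|\theta|^2-y^2p_0-(|\theta|^2-yp_0)^2/p_1.$$
We have $|p_0|\lesssim\tau\mu$, and $y$ is supported in $|\theta|\ge\tau$. By (3.1), the terms with a factor $p_0$ contribute $O(\mu)$. Hence
$$\Sigma(\eta)=\int S|\theta|^4\big(|\theta|^{-2}-p_1^{-1}\big)\,d\theta+O(\mu).$$

Choose a unit vector $e\perp e_1$ with $|\eta+\zeta-\tau(e+ie_1)|\lesssim\mu$. Let $p_2=|\theta|^2+2\tau(e+ie_1)\cdot\theta$, and let $d_2$ be the distance to its zero set. Then $|p_1-p_2|\lesssim\mu(\tau+|\theta|)$. Replacing $p_1$ by $p_2$ costs $O(\mu\log\tau)$, as we see by considering three regions.

- On $d_2\le C\mu$, both $|p_1|^{-1}$ and $|p_2|^{-1}$ have integral $O(\mu)$.
- On $d_2>C\mu$, $|\theta|\le\tau^2$, we have $|p_1^{-1}-p_2^{-1}|\lesssim\mu\,d_2^{-2}(\tau+d_2)^{-1}$. Each dyadic shell contributes $O(\mu)$.
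- On $|\theta|>\tau^2$, the even part of $|\theta|^{-2}-p_j^{-1}$ is $O(\tau^2|\theta|^{-4})$ for $j=1,2$. This contributes $O(1)$.

In spherical coordinates with axis $e\times e_1$, we have $p_2=r^2+2\tau r\sin\alpha\,e^{i\gamma}$. The mean of $1/p_2$ over $\gamma$ is $r^{-2}$ if $r>2\tau\sin\alpha$, and is $0$ if $r<2\tau\sin\alpha$. So the spherical mean of $r^{-2}-1/p_2$ is
$$r^{-2}\big(1-r^2/4\tau^2\big)_+^{1/2}.$$
Integrating in $r$ gives exactly $\Sigma_\tau$. This proves (4.5). ∎

## 5. Faddeev solutions

**Proposition 12.** *Almost surely, for every $q\in\mathcal Q$ and all large dyadic $\tau$, the map $P+K:\mathcal F\to\mathcal H_-^0$ is invertible. There is then exactly one Faddeev solution $u=e^{i\zeta\cdot x}(e^\phi+r)$. For $0<s<1/2$,*
$$\|r\|_{L^4(B_2)}\lessapprox\tau^{-1/4},\qquad\|r\|_{H^s(B_2)}\lessapprox\tau^{s-1/2},\qquad|t_\tau(\ell)-\Sigma_\tau\hat\sigma(\ell)|\lessapprox\tau^{1/2}.$$

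*Proof. Step 1: localization.* The symbol of $F$ satisfies $|\partial^\alpha F|\lesssim\mu^{-|\alpha|}w^{-1}$. Multiplying its convolution kernel by $\chi(8x)$ therefore changes $F:\mathcal H_-\to\mathcal H_+$ by $O(\tau^{-N})$ for every $N$.

Make this change, and redefine $\mathsf f=PF$, $\mathsf n=1-\mathsf f$ and $z=FK_1aA$. Lemmas 10 and 11 remain true. The operators $F,\mathsf f,\mathsf n$ now enlarge supports by at most $1/4$.

*Step 2: invertibility.* Write $\equiv$ for equality up to an error $\lessapprox\mu^{-1/2}$ in $\|\cdot\|_*$. Let $T_1=K_1a$ and $T_2=aK_2a$. By (3.3) and Lemmas 9 and 10, $\|T_j\|_*\lessapprox1$ and
$$aK_1\equiv T_1,\qquad K\equiv T_1+T_2,$$
$$\mathsf nT_1\mathsf n\equiv\mathsf fT_1\mathsf f\equiv\mathsf fT_2\equiv T_2\mathsf f\equiv0.$$
Expanding the product gives
$$(1-aK_1F)(P+K)(1-FT_1)\equiv P+(T_1-T_1\mathsf f-\mathsf fT_1)+T_2-aK_1(2F-FPF)T_1.$$
The first bracket equals $\mathsf nT_1\mathsf n-\mathsf fT_1\mathsf f\equiv0$. Also $2F-FPF=(1+\mathsf n)F$. Lemma 11 therefore yields
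$$(1-aK_1F)(P+K)(1-FT_1)=P+\Sigma_\tau\sigma+E,\qquad\|E\|_*\lessapprox\mu^{-1/2}. \tag{5.1}$$

By Step 1, $E\psi$ is supported in $B_{3/2}$ and depends only on $\psi|_{B_{3/2}}$. So $E$ is also small as a map $\mathcal F\to\mathcal H_-^0$. By Lemma 7, the right side of (5.1) has a uniformly bounded inverse for large $\tau$.

The operators $FT_1$ on $\mathcal F$ and $aK_1F$ on $\mathcal H_-^0$ have norm $\lessapprox1$. Their squares have norm $\lessapprox\mu^{-1/2}$, because $\mathsf fT_1\mathsf f\equiv0$. The identity $(1-T)^{-1}=(1+T)(1-T^2)^{-1}$ shows that the outer factors in (5.1) are invertible. Hence $P+K$ is invertible, and
$$\|(P+K)^{-1}\|_{\mathcal H_-^0\to\mathcal F}\lessapprox1.$$

Condition (1.3) is unchanged when a compactly supported distribution is added to $u$. So $u=e^{i\zeta\cdot x+W^>}v$ is a Faddeev solution exactly when $v\in1+\mathcal F$ and $(P+K)v=0$. There is exactly one such $v$.

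*Step 3: an approximate solution.* Direct expansion gives
$$\begin{aligned}(P+K)(A-z)={}&(P+\Sigma_\tau\sigma)A+\mathsf nT_1A+R_FA\\&+(K-T_1-T_2)A-(K-aK_1)z.\end{aligned}$$
We estimate the five terms in $\mathcal H_-$.

- The first and third are $\lessapprox1$, by Lemmas 8 and 11.
- In the second, replace $A$ by $\chi A$. We have $\|\chi A\|_+\lesssim\tau^{1/2}$ and $\|\mathsf f(\chi A)\|_+=O(\tau^{-N})$. So this term is $\lessapprox\mu^{1/2}$, by Lemma 10.
- The fourth is $\lessapprox\tau^{1/2}\cdot\tau^{-3/2}\cdot\tau=1$, by (3.2) and Lemma 9.
- The fifth is $\lessapprox\tau^{1/2}\cdot\tau^{-1}\|z\|_{H^1_\tau}\lessapprox1$.

Step 2 now gives
$$v=A-z-\psi,\qquad\|\psi\|_{\mathcal F}\lessapprox\mu^{1/2}.$$

*Step 4: the estimates.* By (3.2) and Lemmas 8 and 10, on $B_2$ we have
$$\|v-e^\phi\|_{4}\lessapprox\mu^{1/2}\tau^{-1/4},\qquad\|v-e^\phi\|_{2}\lessapprox\mu^{1/2}\tau^{-1/2},\qquad\|v-e^\phi\|_{H^1}\lessapprox\mu^{1/2}\tau^{1/2}.$$
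Also $\|e^{W^>}-1\|_{C^{s'}}\lessapprox\tau^{s'-1/2}$ for $0<s'<1/2$, and $C^{s'}$ multiplies $H^s$ when $s'>s$. Interpolation gives both bounds on $r=e^{W^>}v-e^\phi$, with an extra factor $\mu^{1/2}$.

Since $p(\ell)=0$, we have $\langle Pf,e^{-i\ell\cdot x}\rangle=0$ for every compactly supported $f$. Therefore
$$t_\tau(\ell)=-\langle Pv,e^{-i\ell\cdot x}\rangle=\Sigma_\tau\hat\sigma(\ell)+\langle P\psi,e^{-i\ell\cdot x}\rangle.$$
The last term is $\lessapprox\mu^{1/2}\tau^{1/2}$.

Neither $r$ nor $t_\tau$ depends on $\delta$. Letting $\delta\to0$ along a sequence removes the factors $\mu^{1/2}$. ∎

Replacing $(e_1,e_2)$ by $(-e_1,-e_2)$ exchanges $\zeta$ with $\zeta'$ and replaces $\phi$ by $-\phi$. So the Faddeev solution $u'$ for $\zeta'$ satisfies
$$uu'=e^{-i\ell\cdot x}(e^\phi+r)(e^{-\phi}+r'), \tag{5.2}$$
where $r'$ obeys the same bounds as $r$.

We also record a continuity property. For fixed $\tau$, Lemma 5 and (2.1) show that $K$ depends norm-continuously on $(\Xi,q)$. Thus invertibility of $P+K$ is an open condition. Where it holds, $t_\tau$ and $u\in L^4_{\rm loc}\cap H^s_{\rm loc}$, for $s<1/2$, depend continuously on $(\Xi,q)$.

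## 6. Proofs of the main results

We work on the event where Proposition 12 holds for $\zeta$ and $\zeta'$, for every $\ell\in\mathbb Q^3$. Part 3 of Theorem 1 is contained in that proposition.

### Proof of part 1

Let $k_1>0$, and let $u$ be an outgoing or square-integrable solution of $(H-k_1^2)u=0$. In the outgoing case its flux vanishes, because (2.2) is real. In both cases Rellich's lemma [CK] shows that $u$ vanishes outside a ball $B_\rho$, $\rho<1$, containing the supports of $a$ and $q$.

Choose a real $\varphi\in C_c^\infty(B_1)$ equal to $1$ near $\overline{B_\rho}$. Then $u$ solves the equation at wavenumber $k$, with $q$ replaced by $q+(k^2-k_1^2)\varphi\in\mathcal Q$. The compactly supported function $e^{-i\zeta\cdot x-W^>}u$ lies in $\mathcal F$ and in the kernel of the corresponding $P+K$. By Proposition 12, $u=0$.

For existence, pose the problem for $e^{-W}u$ on $B_2$, using the exterior Dirichlet-to-Neumann map on $\partial B_2$. The form is coercive plus compact, by (2.1). The Fredholm alternative gives existence and continuous dependence on the incident wave.

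### Proof of part 2

For an entire solution $f$ of $(\Delta+k^2)f=0$, let $u_f$ be the total field with incident wave $f$. With $\mathcal G_+=e^{ik|x|}/(4\pi|x|)$, we have $u_f=f-\mathcal G_+*(\Delta+k^2)u_f$. For entire solutions $f,g$ put
$$\mathcal T(f,g)=\langle(\Delta+k^2)u_f,g\rangle.$$
Then
$$\mathcal T(e^{ik\theta\cdot x},e^{-ik\omega\cdot x})=-4\pi u^\infty(\omega,\theta).$$
By the spherical wave expansion, plane waves span a dense subspace of the entire solutions for locally uniform convergence. So $u^\infty$ determines $\mathcal T$.

The function $N_\zeta=\mathcal G_\zeta-\mathcal G_+$ is an entire solution. Consider the equation
$$f(x)+\mathcal T\big(f,N_\zeta(x-\cdot)\big)=e^{i\zeta\cdot x} \tag{6.1}$$
for an entire solution $f$. If $f$ solves it, then $u_f$ satisfies (1.3). Conversely, let $u$ be a Faddeev solution and put $f=e^{i\zeta\cdot x}-N_\zeta*(\Delta+k^2)u$. Then $u-f$ is outgoing, so $u=u_f$ and (6.1) holds.

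Thus (6.1), which involves only the data, has a unique solution $f$ for large $\tau$. It gives $t_\tau(\ell)=\mathcal T(f,e^{i\zeta'\cdot x})$.

### Proof of part 4

*Step 1: a difference identity.* Let $\mathcal V_1,\mathcal V_2$ be smooth compactly supported potentials with unique Faddeev solutions $u_j,u_j'$. Since $\mathcal G_{\zeta'}(x)=\mathcal G_\zeta(-x)$, substituting (1.3) for the exponentials gives
$$\int\mathcal V_1u_1e^{i\zeta'\cdot x}-\int\mathcal V_2u_2'e^{i\zeta\cdot x}=\int(\mathcal V_1-\mathcal V_2)u_1u_2'.$$
The case $\mathcal V_1=\mathcal V_2$ identifies the second integral with $t_\tau[\mathcal V_2]$. Hence
$$t_\tau[\mathcal V_1]-t_\tau[\mathcal V_2]=\langle\mathcal V_1-\mathcal V_2,\,u_1u_2'\rangle. \tag{6.2}$$

*Step 2: reduction to $q=0$.* Let $q\in C^{-s}$ and $0<s<s'<1/2$. We use the standard product estimate
$$|\langle q,fg\rangle|\lesssim\|q\|_{C^{-s}}\|f\|_{H^{s'}(B_2)}\|g\|_{H^{s'}(B_2)}.$$
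Apply (6.2) to the regularized potentials with and without a mollification of $q$. The counterterms cancel, and we can pass to the limit by the continuity noted after (5.2). Then (5.2) and Proposition 12, applied with and without $q$, give
$$t_\tau[\xi,q]-t_\tau[\xi,0]=\langle q,u_1u_2'\rangle\longrightarrow\hat q(\ell).$$

*Step 3: concentration.* Take $q=0$ and put $M_\tau(\xi)=t_\tau(\ell)-\hat V(\ell)$, with $M_\tau=0$ where $t_\tau$ is undefined. Let $\tilde\xi$ be an independent white noise, and set
$$\xi^\alpha=\xi\cos\alpha+\tilde\xi\sin\alpha,\qquad\dot\xi^\alpha=-\xi\sin\alpha+\tilde\xi\cos\alpha.$$
For each $\alpha$ these are independent white noises.

A Banach-valued trigonometric polynomial of degree at most four satisfies
$$\sup_\alpha\|f(\alpha)\|\le9\max_{0\le j\le8}\|f(2\pi j/9)\|.$$
This applies to $\Xi_\varepsilon(\xi^\alpha)$. Along a subsequence $\varepsilon\to0$, these tuples therefore converge almost surely, uniformly in $\alpha$.

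Proposition 12 was deduced deterministically from bounds on the norms of $\Xi$ and of the objects in Lemmas 10 and 11. Evaluated at $\xi^\alpha$, all of these objects are trigonometric polynomials of degree at most four. So Proposition 12 holds almost surely, uniformly in $\alpha$.

Call a configuration *good* if $P+K$ is invertible for both $\zeta$ and $\zeta'$, and
$$\|uu'-e^{-i\ell\cdot x}\|_{L^2(B_1)}<\tau^{-1/5}.$$
Let $\mathcal E_\tau$ be the event that $\Xi(\xi^\alpha)$ is good for every $\alpha$. By (5.2) and the $L^4$ bounds on $r$ and $r'$, almost surely $\mathcal E_\tau$ occurs for all large dyadic $\tau$.

Fix $\tau$. Goodness is an open condition, and the path $\alpha\mapsto\Xi(\xi^\alpha)$ is compact. So on $\mathcal E_\tau$, the whole regularized path is good for small $\varepsilon$ in the subsequence. The counterterms do not depend on $\alpha$. By (6.2), the regularized quantity $M_{\tau,\varepsilon}$ satisfies
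$$\frac d{d\alpha}M_{\tau,\varepsilon}(\xi^\alpha)=\Big\langle\dot\xi^\alpha,\ \chi(\varepsilon D)h(D)\big[a(uu'-e^{-i\ell\cdot x})\big]\Big\rangle,$$
where $u,u'$ are the solutions for $\Xi_\varepsilon(\xi^\alpha)$.

Let $I_\varepsilon(\alpha)$ be the modulus of the right side when $\Xi_\varepsilon(\xi^\alpha)$ is good, and $0$ otherwise. Conditioning on $\xi^\alpha$ gives $\mathbb EI_\varepsilon(\alpha)\lesssim\tau^{-1/5}$. By Fatou's lemma,
$$\mathbb E\big[1_{\mathcal E_\tau}|M_\tau(\xi)-M_\tau(\tilde\xi)|\big]\le\liminf_{\varepsilon\to0}\int_0^{\pi/2}\mathbb EI_\varepsilon(\alpha)\,d\alpha\lesssim\tau^{-1/5}.$$
This is summable over dyadic $\tau$. Hence, almost surely,
$$M_\tau(\xi)-M_\tau(\tilde\xi)\to0\qquad\text{for all }\ell\in\mathbb Q^3.$$

By Fubini's theorem, we can fix one value of $\tilde\xi$ for which this holds for almost every $\xi$. Set $\beta_\tau(\ell)=M_\tau(\tilde\xi)$. With Step 2, this proves part 4 and completes Theorem 1. ∎

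In particular, once $h$ and $a$ are known, $\beta_\tau$ can be obtained from a single independent sample of the noise.

### Proof of Corollary 2

For $m<1$,
$$\Sigma_\tau\sim c_m\tau^{1-m},\qquad c_m=\frac{2^{-m}}{\pi^2}\int_0^1s^{-m}\sqrt{1-s^2}\,ds,\qquad c_0=\frac1{4\pi}.$$
For $m<1/2$ this dominates the error in part 3. Since $\hat\sigma(0)>0$,
$$1-m=\lim_{\tau\to\infty}\frac{\log|t_\tau(0)|}{\log\tau},\qquad\hat\sigma(\ell)=\lim_{\tau\to\infty}\frac{t_\tau(\ell)}{c_m\tau^{1-m}}.$$
This determines $h$ and $a=\sqrt\sigma$, and hence $\beta_\tau$. Part 4 then gives the continuous function $\hat V$ on $\mathbb Q^3$, and so gives $V$. ∎

### Proof of Corollary 3

Suppose the far-field patterns agree on an event of positive probability. By parts 2 and 4, almost surely on that event,
$$\hat V_1(\ell)-\hat V_2(\ell)=\lim_{\tau\to\infty}\big(\beta^{(2)}_\tau(\ell)-\beta^{(1)}_\tau(\ell)\big),\qquad\ell\in\mathbb Q^3. \tag{6.3}$$
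So on that event $V_1-V_2$ equals a deterministic distribution $g$. The Gaussian laws of $V_1$ and $V_2+g$ on $H^{-2}$ are therefore not mutually singular. By the Feldman–Hájek theorem [Bg], they are equivalent, and so are their centered versions.

Let $V^0=a\langle D\rangle^{-m/2}\xi$, let $\varphi$ be a real test function, and let $e$ be a unit vector. Consider the Gaussian variables
$$g_n=2^{nm/2}\langle V^0,\varphi\,e^{i2^ne\cdot x}\rangle.$$
By Plancherel's theorem, $\mathbb E|g_n|^2\to\int\sigma\varphi^2$. For $n\ne n'$, both $\mathbb Eg_ng_{n'}$ and $\mathbb Eg_n\overline{g_{n'}}$ are $O(2^{-\max(n,n')})$. Hence
$$N^{-1}\sum_{n\le N}|g_n|^2\to\int\sigma\varphi^2\qquad\text{in probability.}$$

Equivalent measures give the same limits in probability. If $m_1<m_2$, the statistic built with $m_1$ tends to zero under the second centered law, which contradicts $a_1\not\equiv0$. By symmetry $m_1=m_2$. Varying $\varphi$ then gives $\sigma_1=\sigma_2$.

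Thus $\beta^{(1)}=\beta^{(2)}$, and (6.3) gives $V_1=V_2$ almost surely on the event where the data agree. ∎
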